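\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
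\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Canonical lattices for irregular holonomic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a functorial global lattice in every holonomic microdifferential module. Together with the extension theorem of Kashiwara--Vilonen, this proves the codimension-three conjecture with no regularity assumption. The same construction gives functorial good filtrations on holonomic $\cD$-modules over algebraic varieties, complex manifolds and rigid analytic spaces in characteristic zero.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and main theorems}
Let $X$ be a complex manifold, and let $\mathring T^*X$ be its cotangent bundle with the zero section removed. It carries the sheaf $\cE$ of microdifferential operators, with the subring $\cE(0)$ of operators of order at most zero. Arguments from complex analytic geometry reach an $\cE$-module through the following structure.

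\begin{definition}
A \emph{lattice} in a coherent $\cE$-module $\cM$ is a coherent $\cE(0)$-submodule which generates $\cM$ over $\cE$.
\end{definition}

Lattices exist locally, but local choices have no reason to glue. Kashiwara and Kawai \cite[Section 5.1]{KK81} constructed a global one when $\cM$ is \emph{regular} holonomic. This is how regularity enters the proof of the codimension-three conjecture for regular systems by Kashiwara and Vilonen, which rests on the following result.

\begin{theorem}[{\cite[Section 1]{KV14}}]\label{KV}
Let $U\subset \mathring T^*X$ be open, let $\Lambda\subset U$ be a closed Lagrangian analytic subset, and let $Y\subset\Lambda$ be a closed analytic subset of codimension at least three in $\Lambda$. Let $\cM$ be a holonomic $\cE$-module on $U\setminus Y$ supported in $\Lambda$. If $\cM$ has a lattice on $U\setminus Y$, then it extends uniquely to a holonomic $\cE$-module on $U$ supported in $\Lambda$.
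\end{theorem}

To our knowledge, it has remained open whether irregular holonomic modules satisfy the lattice hypothesis. Our main result says that they do.

\begin{theorem}\label{main E}
Every holonomic $\cE$-module $\cM$ on an open subset of $\mathring T^*X$ has a lattice $\cM(0)$, such that:
\begin{enumerate}[(i)]
\item (Locality) the formation of $\cM(0)$ commutes with restriction to open subsets;
\item (Functoriality) every morphism $\cM_1\to\cM_2$ sends $\cM_1(0)$ into $\cM_2(0)$.
\end{enumerate}
\end{theorem}

The two theorems combine immediately.

\begin{corollary}[Codimension-three conjecture]\label{codim three}
For $U$, $\Lambda$ and $Y$ as in Theorem \ref{KV}, every holonomic $\cE$-module on $U\setminus Y$ supported in $\Lambda$ extends uniquely to a holonomic $\cE$-module on $U$ supported in $\Lambda$.
\end{corollary}

The construction is algebraic, and it applies to $\cD$-modules over other ground fields.

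\begin{theorem}\label{main D}
Let $X$ be a complex manifold, a smooth variety over a field of characteristic zero, or a smooth rigid space over a non-archimedean field of characteristic zero. Every holonomic $\cD_X$-module has a global good filtration, in such a way that all morphisms are filtered and the filtration commutes with \'etale pullback.
\end{theorem}

\begin{corollary}\label{main push}
Let $f:X\to Y$ be a proper morphism of smooth rigid spaces over a non-archimedean field of characteristic zero. If $\cM$ is a holonomic $\cD_X$-module, then the cohomology sheaves of $f_+\cM$ are holonomic $\cD_Y$-modules.
\end{corollary}

Let us compare these statements with earlier work.

\begin{remark}[Good filtrations]
On complex manifolds, the existence of global good filtrations on holonomic $\cD$-modules is due to Kashiwara--Kawai in the regular case, and to Malgrange \cite{Mal94, Mal96} in general. Malgrange uses his canonical lattice in a meromorphic connection, which Kedlaya \cite{Ked11} later studied on excellent schemes. On algebraic varieties existence is elementary. So in these two settings, the content of Theorem \ref{main D} is the functoriality. Theorem \ref{main E} does not follow formally from Malgrange's result, as an $\cE$-module on $U$ need not come from a $\cD$-module.
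\end{remark}

\begin{remark}[Rigid spaces]
The local theory of holonomic modules on rigid spaces is due to Mebkhout--Narv\'aez-Macarro \cite{MN91}. Filtered modules are the input of the $p$-adic Riemann--Hilbert functor of \cite{Wie26}. Theorem \ref{main D} needs no quasi-compactness or algebraicity. By functoriality, it gives an invariant good filtration on a holonomic module that is equivariant under any group of automorphisms of $X$.
\end{remark}

The proof has two steps, which we outline below.

\subsection{Order at a generic point}
The first step takes place at a generic point of the characteristic variety. After a choice of coordinates and a partial Fourier transform, the module becomes a finite dimensional differential module over a Laurent series field $\kappa((\hbar))$, where $\hbar$ has order $-1$. Such a reduction goes back to Malgrange \cite{Mal81}. The Turrittin--Levelt theorem then gives a filtration by exponents, in the manner of the Deligne--Malgrange lattice.

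\begin{example}
Take $\cM=\cO[1/x]e^{1/x}$ on the line. At the conormal of the origin, the field is $\mathbb C((\xi^{-1}))$ with $\xi=\partial_x$, and the connection is $\theta=-x\partial_x-\frac12$. In the basis $m=e^{1/x}$, $m'=\xi^{-1/2}x^{-1}m$ we have
\[
\theta m=\xi^{1/2}m'-\tfrac12 m,\qquad \theta m'=-\xi^{1/2}m .
\]
The polar parts are $\pm\sqrt{-\xi}$, and both exponents are $-\frac14$. Thus $x^jm$ has order $-\frac14-\frac j2$, and the resulting good filtration is $F_r\cM=x^{-2r}\cO m$ for $r\geq0$.
\end{example}

The difficulty is that a change of coordinates moves the subfield $\kappa((\hbar))$ inside the ring of operators, and changes the polar parts in a nonlinear way. We must show that it neither moves the filtration nor shifts its indices. For regular modules this is the invariance of the order of Kashiwara--Kawai. We reduce to that case by viewing an exponential factor as an automorphism $\exp(\ad P)$ of a ramified ring of operators, where $P$ has order less than one. The group of these automorphisms is independent of coordinates. In any coordinates, each of its elements is an exponential factor times an automorphism that does not change regular modules (Lemma \ref{twist}).

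\subsection{Rees modules}
The second step recovers a good filtration from its values at the generic points. The Rees construction turns a filtered module into a one-parameter deformation of its associated graded module. Dualizing this deformation gives a filtration with no embedded primes, and that filtration bounds the one we want. Filtrations with pure graded module are a classical tool, going back to Gabber and Bj\"ork (see \cite[Appendix IV]{Bjo93}); we include the short argument that we need.

\subsection{Other comments}
\begin{remark}[Normalization]
As for Deligne's canonical extension, one choice is made once and for all: a ``real part'' function on the ground field. Over $\mathbb C$ one may take the usual real part. We do not claim that surjections are strict for our filtrations.
\end{remark}

\paragraph{\textbf{Leitfaden of the paper}}
Section \ref{sec symbols} describes the ring of operators at a generic point of a conic Lagrangian. Section \ref{sec generic} constructs the filtration there and proves its invariance (Theorem \ref{generic}). Theorems \ref{main E} and \ref{main D} are proved in Section \ref{sec global}, and Corollary \ref{main push} in Section \ref{sec push}.\\

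\paragraph{\textbf{Conventions and notations}}
The ground field $k$ has characteristic zero, and $X$ has dimension $n$. Fix a $\mathbb Q$-linear map $\rho:k\to\mathbb R$ with $\rho(1)=1$. For $\lambda$ algebraic over $k$, put
\[
\rho(\lambda)=\rho(\mathrm{tr}_{k(\lambda)/k}\lambda)/[k(\lambda):k].
\]
Conjugate elements have the same value, and $\rho(\lambda+b)=\rho(\lambda)+b$ for $b\in\mathbb Q$. Filtrations are increasing and exhaustive. A filtration is \emph{good} if its Rees module is finitely generated (for sheaves, locally so). Two filtrations are \emph{commensurable} if each is contained in a shift of the other. Points of varieties and of rigid spaces are closed, respectively classical, points.

\section{Operators at a Lagrangian point}\label{sec symbols}
In this section, we set up a symbol calculus that covers all of our geometric settings.

\subsection{Symbol algebras}
A \emph{chart} of $X$ is a connected affine open, a connected affinoid open, or a closed polydisc, according to the setting, together with \'etale coordinates $x_1,\dots,x_n$. Functions on a closed polydisc are holomorphic in some neighborhood of it.

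\begin{definition}\label{symbol algebra}
A \emph{symbol algebra} is a graded ring $B$ of one of the following forms, with $\deg \xi_i=1$:
\begin{enumerate}
\item[(D)] $A[\xi_1,\dots,\xi_n]$, where $A$ is the ring of functions on a chart, or the local ring at one of its points;
\item[(E)] $O[\xi_n^{\pm1}]$, where $k=\mathbb C$ and $O$ is the ring of holomorphic functions of $x_1,\dots,x_n$, $\xi_1/\xi_n,\dots,\xi_{n-1}/\xi_n$ near a closed polydisc or near a point.
\end{enumerate}
\end{definition}

Such a ring is regular and noetherian (for polydiscs, see \cite{Fri67}). It has the commuting derivations $\partial/\partial x_i$ and $\partial/\partial\xi_i$, hence a Poisson bracket. The derivation $\Eu=\sum\xi_i\,\partial/\partial\xi_i$ multiplies a homogeneous element by its degree. Every homogeneous prime $\fp$ lies in a maximal ideal of height $2n$ whose residue field is finite over $k$. So the Jacobian criterion \cite[Theorem 102]{Mat80} applies: a regular system of parameters of $B_\fp$ has linearly independent gradients modulo $\fp$.

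\begin{definition}
A \emph{Lagrangian prime} of $B$ is a homogeneous prime $\fp$ of height $n$ such that $\{\fp,\fp\}\subset\fp$.
\end{definition}

Until Section \ref{sec global}, we fix a Lagrangian prime $\fp$ that does not contain all of the $\xi_i$.

\begin{construction}\label{rings}
Invert the homogeneous elements outside $\fp$ and complete each graded piece $\fp$-adically. This gives a graded ring $S$, flat over $B$. We still write $\fp$ for its maximal homogeneous ideal. The quotient is
\[
K=S/\fp=\kappa[\hbar^{\pm1}],
\]
where $\kappa$ is a field and $\deg\hbar=-1$.

A \emph{ramified extension} of $K$ is a $\frac1e\ZZ$-graded ring $K'=\kappa'[\hbar^{\pm1/e}]$, with $\kappa'/\kappa$ finite and $e\geq 1$. Any two are contained in a third, even for different choices of $\hbar$. By Hensel's lemma, $K'$ lifts uniquely to a graded finite \'etale $S$-algebra $S'$. The derivations of $B$ extend to $S$ and then uniquely to $S'$.

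Let $E'$ be the set of series $\sum_{a\le a_0}p_a$ with $p_a\in S'_a$, with the usual product of symbols
\begin{equation}\label{leibniz}
P\circ Q=\sum_\alpha\frac1{\alpha!}\,\frac{\partial^\alpha P}{\partial\xi^\alpha}\,\frac{\partial^\alpha Q}{\partial x^\alpha}.
\end{equation}
It is complete for the filtration $E'_{\le a}$ by order, its associated graded ring is $S'$, and
\[
[E'_{\le a},E'_{\le b}]\subset E'_{\le a+b-1}.
\]
For $K'=K$ we denote this ring by $E$, or by $E_\fp$.
\end{construction}

\begin{remark}[Change of coordinates]\label{coordinates}
The rules expressing a change of the coordinates $x$, and the formal adjoint, on total symbols are series of differential operators with coefficients in $B$. Only finitely many terms lower the degree by a given amount. So the first rule makes sense over $S'$, and the second over $S$. The identities they satisfy, such as their compatibility with \eqref{leibniz}, are identities between differential or bidifferential operators. These can be tested on polynomials in $x$ and $\xi$, so they persist.

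It follows that the filtered rings $E\subset E'$ do not depend on the coordinates. Each coordinate system gives an anti-involution $*$ of $E$, with $x_i^*=x_i$ and $\xi_i^*=-\xi_i$, acting by $(-1)^m$ on $S_m$. The anti-involutions of two coordinate systems differ by conjugation by the Jacobian determinant, which is a unit of $E_{\le0}$.
\end{remark}

\subsection{Polarizations}
Given coordinates and a partition $\{1,\dots,n\}=I\sqcup J$, put
\[
(y_i,\eta_i)=(x_i,\xi_i)\ \ (i\in I),\qquad (y_j,\eta_j)=(\xi_j,-x_j)\ \ (j\in J).
\]

\begin{definition}
These data form a \emph{polarization} if $\det(\partial f_l/\partial\eta_i)\notin\fp$, for homogeneous generators $f_1,\dots,f_n$ of $\fp\subset S$.
\end{definition}

The gradients of the $f_l$ span a Lagrangian subspace modulo $\fp$, and any Lagrangian subspace is transverse to one of the $2^n$ coordinate Lagrangian subspaces. Hence every coordinate system belongs to a polarization. We fix one.

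The Taylor map
\[
f\longmapsto\sum_\alpha\Bigl(\frac{\partial^\alpha f}{\partial\eta^\alpha}\bmod\fp\Bigr)\frac{Z^\alpha}{\alpha!}
\]
is a homomorphism from $S'$ to the ring of graded power series over $K'$ in variables $Z_i$ of degree $\deg\eta_i$. It is an isomorphism on the $\fp$-adic graded rings, hence an isomorphism. We use it to identify $K'$ with the subring of $S'$ killed by all $\partial/\partial\eta_i$. Then $\fp$ is generated by the elements
\[
\zeta_i=\eta_i-\bar\eta_i,\qquad\text{where }\bar\eta_i\in K\text{ is the class of }\eta_i .
\]
The subring $K'$ contains the $y_i$ and is stable under the $\partial/\partial y_i$. In particular $\xi_j$ is a unit of $K$ for $j\in J$.

By \eqref{leibniz}, the series with coefficients in $K'$ multiply in the ordinary way. They form a subfield $L'=\kappa'((\hbar^{1/e}))$ of $E'$; we write $L\subset E$ when $K'=K$. Comparing graded rings gives $E'=L'\otimes_LE$. Define operators of order one in $E$, and derivations of $L'$, by
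\[
D_i=\zeta_i,\quad \delta_i=\frac{\partial}{\partial x_i}\quad(i\in I),\qquad
D_j=\xi_j\circ\zeta_j,\quad\delta_j=\xi_j\frac{\partial}{\partial\xi_j}\quad(j\in J),
\]
and put
\[
\theta=\frac12\sum_{j\in J}(\xi_j\circ\zeta_j+\zeta_j\circ\xi_j)=\sum_{j\in J}D_j+\frac{|J|}2 .
\]
From now on we omit the sign $\circ$.

\begin{lemma}\label{structure}
The following hold.
\begin{enumerate}[(i)]
\item The $D_i$ commute. For $f\in L'$ we have $[D_i,f]=\delta_i(f)$ and $[\theta,f]=\Eu(f)$.
\item We have $\theta^*=-\theta$.
\item We have $E'_{\le a}=L'_{\le a}+\sum_iE'_{\le a-1}D_i$ for all $a\in\frac1e\ZZ$.
\item An element of $\kappa'$ killed by all $\delta_i$ is algebraic over $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Formula \eqref{leibniz} gives $[\zeta_i,f]=[\eta_i,f]=\partial f/\partial y_i$ for $f\in L'$. Therefore
\[
[\zeta_i,\zeta_j]=\partial\bar\eta_i/\partial y_j-\partial\bar\eta_j/\partial y_i=\{\zeta_i,\zeta_j\}.
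\]
This element lies in $K\cap\fp=0$. Part (i) follows, since $\Eu=\sum_{j\in J}\delta_j$ on $L'$.

Each operator $\partial^2/\partial x_i\partial\xi_i$ kills $K$, so $*$ acts on $K_m$ by $(-1)^m$. Thus $\zeta_j^*=\zeta_j$ for $j\in J$, which gives (ii).

Part (iii) holds on principal symbols, and follows by successive approximation.

For (iv), the coefficients of the minimal polynomial over $\kappa$ are also killed by the $\delta_i$, so we may assume that the element $c$ lies in $\kappa$. It is killed by the derivations $\{f,-\}$ for $f\in\fp$, and these span a space of rank $n$. Complete $B/\fp$ at a maximal ideal as after Definition \ref{symbol algebra}, and divide by a minimal prime. We obtain a domain containing $B/\fp$ which is finite over a ring $k_1[[z_1,\dots,z_n]]$, with $k_1/k$ finite. The derivations extend continuously to it, and by rank they span the $\partial/\partial z_i$ over its fraction field. So the minimal polynomial of $c$ over $\Frac k_1[[z]]$ has coefficients in $k_1$.
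\end{proof}

\section{Canonical filtration at a Lagrangian point}\label{sec generic}
In this section, we filter the modules supported at $\fp$, and show that the result depends on no choice other than $\rho$.

\subsection{Differential modules}
We keep the polarization fixed. Let $N$ be a finite dimensional $L'$-vector space. A \emph{lattice filtration} on $N$ is an increasing family $(F_a)_{a\in\mathbb R}$ of $L'_{\le0}$-lattices, with $L'_{\le b}F_a\subset F_{a+b}$, which is right continuous and has a discrete set of jumps. We write $\gr_a=F_a/F_{<a}$. Any two lattice filtrations are commensurable, and $N$ is complete for each.

A \emph{differential module} is such a space with an additive operator $\theta$ satisfying $[\theta,f]=\Eu(f)$ for $f\in L'$. A \emph{polar part} is an element of $\bigoplus_{b>0}K'_b$.

\begin{definition}
A differential module with a lattice filtration is \emph{elementary of type $\varphi$}, for a polar part $\varphi$, if $\theta-\varphi$ preserves the filtration and is annihilated on each $\gr_a$ by a nonzero polynomial over $k$ all of whose roots $\lambda$ satisfy $\rho(\lambda)=a$. It is \emph{split} if it is a finite filtered direct sum of elementary ones.
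\end{definition}

A split module remains split after any extension of $\kappa'$ or further ramification, with the tensor product filtration.

\begin{lemma}\label{unique}
An $L'$-linear map between split modules which commutes with $\theta$ is filtered. In particular, a differential module has at most one split filtration.
\end{lemma}
\begin{proof}
It suffices to treat a nonzero map $f$ between elementary modules, of types $\varphi_1$ and $\varphi_2$. Let $c$ be the least real number such that $f(F_a)\subset F_{a+c}$ for all $a$. The map
\[
(\varphi_1-\varphi_2)f=(\theta-\varphi_2)f-f(\theta-\varphi_1)
\]
also sends $F_a$ into $F_{a+c}$. A nonzero polar part has positive order, so $\varphi_1=\varphi_2$. For some $a$, the induced map $\gr_a\to\gr_{a+c}$ is nonzero, and it commutes with $\theta-\varphi_1$. The two annihilating polynomials then have a common root, so $c=0$.
\end{proof}

\subsection{Regular modules and their twists}
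We call an $E'$-module \emph{holonomic} if it has a good filtration $G$ whose graded module is killed by a power of $\fp$. Such a module is finite dimensional over $L'$, the filtration $G$ is a lattice filtration, and the operator $\theta$ makes it a differential module. Submodules are again holonomic.

A \emph{filtered module} will mean a holonomic $E'$-module with a lattice filtration satisfying $E'_{\le b}F_a\subset F_{a+b}$. This notion does not depend on the polarization, because the lattice condition then says that $F$ is commensurable with $G$.

\begin{lemma}\label{closure}
Let $N$ be a holonomic $E'$-module.
\begin{enumerate}[(i)]
\item An $L'$-subspace stable under the $D_i$ is an $E'$-submodule.
\item A lattice filtration stable under the $D_i$ makes $N$ a filtered module.
\end{enumerate}
\end{lemma}
\begin{proof}
Iterating Lemma \ref{structure} (iii), for each $r$ we get
\[
E'_{\le b}=\sum_{|\alpha|<r}L'_{\le b-|\alpha|}D^\alpha+\sum_{|\alpha|=r}E'_{\le b-r}D^\alpha .
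\]
If $\fp^s$ kills $\gr^GN$, the second sum sends $G_a$ into $G_{a+b-\lfloor r/s\rfloor/e}$. So its contribution tends to zero as $r$ grows. Both claims follow, as subspaces and lattices are closed.
\end{proof}

For $m\in\ZZ$, let $\fa_m\subset E_{\le m}$ be the set of operators whose symbol of degree $m$ lies in $\fp$. Note that we use the unramified ring here. We have
\[
\fa_1=E_{\le0}+\sum_iE_{\le0}D_i,\qquad \fa_0=E_{\le-1}\fa_1 .
\]

\begin{definition}
A filtered module is \emph{regular} if $\fa_1$ preserves its filtration, and it is elementary of type $0$.
\end{definition}

The next lemma is a form of the invariance of the order in \cite{KK81}.

\begin{lemma}\label{regular}
Regularity does not depend on the polarization.
\end{lemma}
\begin{proof}
Let $\theta_1$ and $\theta_2$ be the operators of two polarizations, and let $*$ be the anti-involution of the first. Consider the additive group
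\[
\mathfrak j=\fa_0+\fa_0\fa_1+\fa_1\fa_0\subset E.
\]
It is stable under $*$, and it sends $F_a$ into $F_{a-1}$ whenever $\fa_1$ preserves $F$. So it is enough to prove $\theta_1-\theta_2\in\mathfrak j$.

The map $f\mapsto\{f,-\}$ from $\fp/\fp^2$ to the derivations of $S/\fp$ is injective, since it sends the basis $\zeta_i$ to the $\partial/\partial y_i$. It sends the principal symbols of both $\theta_1$ and $\theta_2$ to $\Eu$. Their difference thus lies in $\fp^2$, and
\[
\theta_1-\theta_2\equiv c\pmod{\mathfrak j}
\]
for some $c\in E_{\le0}$. We have $c^*-c\in E_{\le-1}\subset\mathfrak j$. By Lemma \ref{structure} (ii) and Remark \ref{coordinates}, we also have $\theta_1^*=-\theta_1$ and $\theta_2^*=-g\theta_2g^{-1}$ for a unit $g$ of $E_{\le0}$. Adding the congruence to its adjoint gives
\[
2c\equiv-[\theta_2,g]g^{-1}\pmod{\mathfrak j}.
\]
Modulo $\fp$, the degree zero symbol of $[\theta_2,g]$ is $\Eu$ applied to the symbol of $g$, which is zero. Hence $[\theta_2,g]g^{-1}\in\fa_0$, and $c\in\mathfrak j$.
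\end{proof}

Now put $\fu^j=E'_{\le1-j/e}$ for $j\geq1$. Then $\fu=\fu^1$ is the space of operators of order less than one, and $[\fu^i,\fu^j]\subset\fu^{i+j}$. For $P\in\fu$, the derivation $\ad P$ lowers the order by at least $1/e$. So $u=\exp(\ad P)$ is a filtered automorphism of $E'$ inducing the identity on $S'$.

For a holonomic module $N$, let $N^u$ be the same space with $Q\in E'$ acting by $u(Q)$. It is holonomic, and a filtration makes $N^u$ a filtered module if and only if it makes $N$ one. We have $(N^w)^v=N^{wv}$. If $w=\exp(\ad\psi)$ with $\psi\in L'\cap\fu$, then $w$ fixes $L'$ and
\begin{equation}\label{exp factor}
w(D_i)=D_i-\delta_i(\psi),\qquad w(\theta)=\theta-\Eu(\psi).
\end{equation}

\begin{lemma}\label{twist}
Let $N$ be a filtered module such that $N^{u}$ is regular, where $u=\exp(\ad P)$ and $P\in\fu$. Then $N$ is elementary with respect to every polarization.
\end{lemma}
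\begin{proof}
Fix any polarization. By Lemma \ref{regular}, the module $R=N^u$ is regular for it. By Lemma \ref{structure} (iii),
\begin{equation}\label{decomp}
\fu^j=(L'\cap\fu^j)+\sum_iE'_{\le-j/e}D_i .
\end{equation}
The Campbell--Hausdorff series $H(\psi,Q)$ converges on $\fu\times\fu$. Adding elements of $\fu^j$ to $\psi$ and $Q$ changes $H(\psi,Q)$ by their sum, modulo $\fu^{j+1}$. So by \eqref{decomp} and successive approximation, we find
\[
\psi\in L'\cap\fu,\qquad Q\in\sum_iE'_{\le-1/e}D_i
\]
with $H(\psi,Q)=P$. Thus $u=wv$ for $w=\exp(\ad\psi)$ and $v=\exp(\ad Q)$, and $N^w=R^{v^{-1}}$.

On the regular module $R$ the $D_i$ preserve the filtration, so $Q$ sends $F_a$ into $F_{a-1/e}$. The series $e^{\pm Q}$ therefore define mutually inverse filtered bijections of $R$. For $T\in E'$, we have $e^{-Q}Te^{Q}=v^{-1}(T)$ as operators on $R$. This says that $e^{-Q}$ is an isomorphism of filtered modules from $R$ to $R^{v^{-1}}$. Hence $N^w$ is regular.

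Finally, $\Eu(\psi)$ has no term of degree zero. It is the sum of a polar part $\varphi$ and an element of negative order, and the latter acts by zero on each $\gr_a$. By \eqref{exp factor}, the module $N$ is elementary of type $\varphi$.
\end{proof}

\subsection{Existence and invariance}
We next show that twists of regular modules account for everything.

\begin{proposition}\label{existence}
Let $N$ be a holonomic $E$-module. For every sufficiently large ramified extension $K'$, the module $N'=E'\otimes_EN$ is a finite direct sum of submodules, each of which has a filtration satisfying the hypothesis of Lemma \ref{twist}.
\end{proposition}
\begin{proof}
Choose a polarization, so that $N'=L'\otimes_LN$. By the Turrittin--Levelt theorem \cite{Lev75}, for $K'$ large there is a decomposition
\[
N'=\bigoplus_\varphi N_\varphi,\qquad N_\varphi=L'\otimes_{\kappa'}W_\varphi,
\]
indexed by distinct polar parts. Here $W_\varphi$ is a nonzero finite dimensional $\kappa'$-space, stable under $\theta-\varphi$, on which this operator has its eigenvalues in $\kappa'$.

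For $\lambda\in\kappa'$, let $W_{\varphi,\lambda}\subset N'$ be the generalized kernel of $T=\theta-\varphi-\lambda$. The operator $T$ is injective on the other summands. So $W_{\varphi,\lambda}$ is the sum of its intersections with the spaces $K'_bW_\varphi$, and is finite dimensional over $\kappa'$. We have $K'_bW_{\varphi,\lambda}=W_{\varphi,\lambda+b}$, and these spaces span $N_\varphi$ over $L'$.

\emph{Step 1: the other derivations.}
Let $\psi$ be the polar part with $\Eu(\psi)=\varphi$, and put $D_i'=D_i-\delta_i(\psi)$. By Lemma \ref{structure} (i), the operator $D_i'$ commutes with $\theta-\varphi$. Hence $[T,D_i']=\delta_i(\lambda)$, and
\[
T^{r+1}D_i'=D_i'T^{r+1}+(r+1)\delta_i(\lambda)T^r .
\]
So $D_i'$ preserves $W_{\varphi,\lambda}$. By Lemma \ref{closure} (i), each $N_\varphi$ is an $E'$-submodule. If $W_{\varphi,\lambda}\neq0$, the trace of the relation $[D_i',\theta-\varphi]=0$ on this space gives $\delta_i(\lambda)=0$. Thus $\lambda$ is algebraic over $k$ by Lemma \ref{structure} (iv).

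\emph{Step 2: the filtration.}
We may now define
\[
F_aN_\varphi=\sum_{\rho(\lambda)\le a}L'_{\le0}W_{\varphi,\lambda}.
\]
This is a lattice filtration. It is stable under the $D_i'$, and it makes $N_\varphi$ elementary of type $\varphi$.

\emph{Step 3: the twist.}
The operator $\hbar\theta$ lies in $\fa_0$, so $(\hbar\theta)^rm$ tends to zero for every $m\in N'$. If $\varphi$ had order at least one, then $\hbar\theta=\hbar\varphi+\hbar(\theta-\varphi)$ would not lower the $F$-order of any nonzero vector of $N_\varphi$. Hence $\psi\in\fu$, and we can form $w=\exp(\ad\psi)$. On $N_\varphi^w$ the operator $D_i$ acts by $D_i'$, and $\theta$ acts by $\theta-\varphi$. By Lemma \ref{closure} (ii), it is a filtered module, and by Step 2 it is regular.
\end{proof}

A \emph{flat map of symbol algebras} will mean a flat graded $k$-algebra map $B\to\wt B$ which respects the coordinates and commutes with the $2n$ derivations. Let $\wt\fp$ be a minimal prime over $\fp\wt B$. By the Jacobian criterion, $\fp$ generates $\wt\fp$ locally. So $\wt\fp$ is a Lagrangian prime, a polarization for $\fp$ is one for $\wt\fp$, and there is a filtered map $E_\fp\to E_{\wt\fp}$. This map sends $L$ into $\wt L$, and $\theta$ to $\theta$.

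\begin{theorem}\label{generic}
Every holonomic $E_\fp$-module $N$ has a \emph{canonical filtration} $F$, making it a filtered module, with the following properties.
\begin{enumerate}[(i)]
\item It is independent of the coordinates and the polarization.
\item It is preserved by all $E_\fp$-linear maps.
\item For a flat map of symbol algebras and $\wt\fp$ as above, we have
\[
E_{\wt\fp}\otimes_{E_\fp}N=\wt L\otimes_LN,\qquad F_a(\wt L\otimes_LN)=\wt L_{\le0}\otimes_{L_{\le0}}F_aN .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Give $N'$ the direct sum filtration of Proposition \ref{existence}, and put $F_aN=N\cap F_aN'$. By Lemma \ref{twist}, the filtration of $N'$ is split for every polarization. After enlarging $K'$, Lemma \ref{unique} shows that it is independent of all choices and functorial. This proves (i) and (ii).

The first equality in (iii) is checked on the graded modules of a good filtration; these have finite length, and $\wt S/\wt\fp^{\,r}=\wt K\otimes_KS/\fp^r$. For the second, write $L'\otimes_L\wt L$ as a finite product of fields $\wt L'_i$. Then
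\[
L'_{\le0}\otimes_{L_{\le0}}\wt L_{\le0}=\prod_i\wt L'_{i,\le0}.
\]
The filtration on each $\wt L'_i\otimes_{L'}N'$ is split, so its preimage in $\wt L\otimes_LN$ is the canonical one. The claim follows because the flat base change $L_{\le0}\to\wt L_{\le0}$ commutes with the intersection $N\cap F_aN'$.
\end{proof}

\section{From generic to global}\label{sec global}
In this section, we assemble the filtrations at the generic points into a good filtration, and prove the main theorems.

\subsection{Rees module and purity}
Let $R$ be either the ring of differential operators $A\langle\partial_1,\dots,\partial_n\rangle$, with $A$ as in Definition \ref{symbol algebra} (D), or a stalk $\cE_p$. Then $B=\gr R$ is a symbol algebra. Good filtrations on $R$-modules are indexed by $\ZZ$. We use the following standard facts (\cite{MN91}, \cite{Bjo93}, \cite{Sch85}).
\begin{itemize}
\item The Rees ring $R^h=\bigoplus_mR_{\le m}h^m$ is noetherian, and good filtrations are separated.
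\item A finitely generated module $M$ is holonomic if all minimal primes of $\gr M$ have height $n$. These are then Lagrangian primes, by involutivity \cite{Gab81}.
\item If $M$ is holonomic, so is the right module $M^\vee=\Ext^n_R(M,R)$, and $M\cong\Ext^n_R(M^\vee,R)$.
\end{itemize}

For a Lagrangian prime $\fp$ not containing all $\xi_i$, put $M_\fp=E_\fp\otimes_RM$. A good filtration on $M$ induces one on $M_\fp$, and
\begin{equation}\label{gr}
\gr M_\fp=S\otimes_B\gr M .
\end{equation}
Indeed, lift three terms of a graded free resolution of $\gr M$ to a filtered free resolution of $M$. After tensoring with $E_\fp$, it stays exact on graded modules by flatness, and so is strictly exact by completeness. If $M$ is holonomic, $M_\fp$ is thus a holonomic $E_\fp$-module. It vanishes unless $\fp$ is a minimal prime of $\gr M$.

In case (D) there is one further Lagrangian prime, the zero section $\fp=(\xi_1,\dots,\xi_n)$. Here we set $S=\Frac(A)[\xi]$ and $M_\fp=\Frac(A)\otimes_AM$. Then \eqref{gr} still holds, and $M_\fp$ is finite dimensional over $\Frac(A)$. We define its canonical filtration by $F_a=0$ for $a<0$ and $F_a=M_\fp$ for $a\geq0$. It is commensurable with the good filtrations, functorial, and compatible with base change.

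\begin{definition}
A good filtration on a holonomic $R$-module $M$ is \emph{pure} if all associated primes of $\gr M$ have height $n$. It is \emph{canonical} if it is pure and induces the canonical filtration (in integer degrees) on every $M_\fp$.
\end{definition}

If $G$ is pure, a nonzero symbol in $\gr^GM$ survives in some $\gr^GM_\fp$. Therefore
\begin{equation}\label{recover}
G_mM=\{v\in M\mid 1\otimes v\in G_mM_\fp\text{ for all Lagrangian primes }\fp\}.
\end{equation}

\begin{lemma}\label{pure}
Every holonomic $R$-module has a pure good filtration.
\end{lemma}
\begin{proof}
Let $N$ be the Rees module of a good filtration on $M^\vee$, and put $\bar N=N/hN$. As $h$ is a nonzerodivisor on $N$, we have $\Ext^i_{R^h}(N,B)=\Ext^i_B(\bar N,B)$. This vanishes for $i<n$. So for $P=\Ext^n_{R^h}(N,R^h)$ there is an exact sequence
\[
0\longrightarrow P\xrightarrow{\ h\ }P\longrightarrow\Ext^n_B(\bar N,B).
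\]
Thus $P$ is the Rees module of a good filtration on $P/(h-1)P\cong M$, and its graded module embeds in $\Ext^n_B(\bar N,B)$. For a regular sequence $f_1,\dots,f_n$ annihilating $\bar N$, the latter is $\mathrm{Hom}_B(\bar N,B/(f_1,\dots,f_n))$. All of its associated primes have height $n$.
\end{proof}

\begin{proposition}\label{canonical}
A holonomic $R$-module has a unique canonical good filtration, and this filtration is preserved by all $R$-linear maps.
\end{proposition}
\begin{proof}
By \eqref{recover}, the only candidate is
\[
F_mM=\{v\in M\mid1\otimes v\in F_mM_\fp\text{ for all Lagrangian primes }\fp\}.
\]
It is compatible with the filtration of $R$, and functorial by Theorem \ref{generic}.

Take a pure good filtration $G$. Only finitely many $M_\fp$ are nonzero, and on each of them $F$ and $G$ are commensurable. By \eqref{recover} there is a $c$ with $G_{m-c}M\subset F_mM\subset G_{m+c}M$ for all $m$. Since $R^h$ is noetherian, $F$ is good.

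By construction there is an injection
\[
\gr^FM\longrightarrow\bigoplus_\fp\gr^FM_\fp,
\]
where we take graded modules for integer indices. The summand at $\fp$ is an $S$-module killed by a power of $\fp$, so $F$ is pure. Localizing at $\fp$ kills the other summands, and shows that $S\otimes_B\gr^FM\to\gr^FM_\fp$ is injective. By \eqref{gr}, the identity of $M_\fp$ is then a filtered map from the induced filtration to the canonical one which is injective on graded modules. So these two filtrations coincide.
\end{proof}

We also record the effect of a flat map $B\to\wt B$ of symbol algebras on a finite graded $B$-module $H$. The fibers of such a map are Cohen--Macaulay, so
\begin{equation}\label{ass}
\mathrm{Ass}(\wt B\otimes_BH)=\bigcup_{\fq\in\mathrm{Ass}(H)}\{\text{minimal primes over }\fq\wt B\}.
\end{equation}
Each minimal prime over $\fq\wt B$ contracts to $\fq$ and has the same height as $\fq$.

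\subsection{Proof of the main theorems}
In both theorems, the filtration is characterized by being canonical on every stalk. This condition is independent of coordinates by Theorem \ref{generic}. Inclusions of coherent subsheaves are detected on stalks. So by Proposition \ref{canonical}, a good filtration satisfying it is unique and functorial. It therefore suffices to prove existence locally.

\begin{proof}[Proof of Theorem \ref{main D}]
Choose a chart, with ring $A$, on which $\cM$ has a good filtration. On this chart, $\cM$ is the sheaf attached to a holonomic module $M$ over $A\langle\partial_1,\dots,\partial_n\rangle$. The canonical filtration of $M$ consists of finite $A$-modules, and defines a good filtration of $\cM$.

For a point $x$ of the chart, $A[\xi]\to\cO_{X,x}[\xi]$ is a flat map of symbol algebras. The filtration on $\cM_x=\cO_{X,x}\otimes_AM$ is pure by \eqref{ass}, and hence canonical by Theorem \ref{generic} (iii). The same argument, applied to the maps of local rings induced by an \'etale morphism, gives the compatibility with \'etale pullback.
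\end{proof}

\begin{proof}[Proof of Theorem \ref{main E}]
A good filtration of an $\cE$-module is the same as a lattice $\cL$, by $F_m=\cE(m)\cL$. Locally, $\cM$ is the inverse image of a coherent module on the projective cotangent bundle, so we work there. Fix a point $p$, and choose coordinates with $\xi_n(p)\neq0$.

The canonical lattice in $\cM_p$ is finitely generated over $\cE(0)_p$. So it is the stalk of a lattice $\cL$ defined near $p$. We show that $\cL_q$ is canonical for all $q$ near $p$.

Choose an exact sequence
\begin{equation}\label{presentation}
\cE(0)^{r_2}\longrightarrow\cE(0)^{r_1}\longrightarrow\cE(0)^{r_0}\longrightarrow\cL\longrightarrow0
\end{equation}
on a neighborhood of a closed polydisc $\Delta$ centered at $p$. It remains exact on principal symbols, because $\partial_n^{-1}$ acts injectively on $\cL$. Put
\[
B=\cO(\Delta)[\xi_n^{\pm1}],\qquad H=\Gamma(\Delta,\cL/\cE(-1)\cL)[\xi_n^{\pm1}].
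\]
By Cartan's Theorem B, the symbols of \eqref{presentation} give a partial free resolution of $H$ over $B$. For $q\in\Delta$, the map $B\to B_q=\gr\cE_q$ is a flat map of symbol algebras, and $\gr\cM_q=B_q\otimes_BH$.

The module $H$ has finitely many associated primes, all homogeneous. One that generates the unit ideal of $B_p$ also generates the unit ideal of $B_q$ for $q$ near $p$. So by \eqref{ass}, we only need to consider the others. Let $\fq$ be one of them. It is the contraction of an associated prime $\fp$ of $\gr\cM_p$, of the same height. As the filtration at $p$ is pure, $\fq$ is a Lagrangian prime. By \eqref{ass} again, the filtration at $q$ is pure.

The matrices in \eqref{presentation} have symbols with coefficients in $B$. They define a holonomic $E_\fq$-module $N$ with a good filtration $G$. For $q\in\Delta$ and any minimal prime $\wt\fp$ over $\fq B_q$, the module $(\cM_q)_{\wt\fp}$ with the filtration induced by $\cL_q$ is the base change of $(N,G)$ to $E_{\wt\fp}$.

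Take first $q=p$ and $\wt\fp=\fp$. This base change is canonical. By Theorem \ref{generic} (iii) and the faithful flatness of $L_{\le0}\to\wt L_{\le0}$, the filtration $G$ is itself canonical. Then all of its base changes are canonical, by the same theorem. This proves that $\cL_q$ is canonical for $q$ near $p$.
\end{proof}

\section{Direct images on rigid spaces}\label{sec push}
In this section, we deduce Corollary \ref{main push}. Given a global good filtration, one can follow Kashiwara's argument in the complex case \cite{Kas76}. We indicate how it goes for rigid spaces.

\subsection{Coherence}
We work with right modules, and may assume that $Y$ is an affinoid chart of dimension $m$ with ring $A$. Write $\gr\cD_Y=\cO_Y[\eta_1,\dots,\eta_m]$. Let $\Lambda\subset T^*X$ be the characteristic variety of $\cM$, and consider the natural maps
\[
T^*X\xleftarrow{\ f_d\ }X\times_YT^*Y\xrightarrow{\ f_\pi\ }T^*Y .
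\]
Put $W=f_d^{-1}(\Lambda)$. As $f_\pi$ is proper, $f_\pi(W)$ is a closed analytic subset.

\begin{lemma}\label{coherence}
The cohomology sheaves of $f_+\cM$ are coherent $\cD_Y$-modules. Their characteristic varieties lie in the union of $f_\pi(W)$ and the zero section.
\end{lemma}
\begin{proof}
We have $f_+\cM=Rf_*C$, where $C$ is the Spencer complex with terms
\[
C^{-i}=\cM\otimes_{\cO_X}\wedge^iT_X\otimes_{\cO_X}f^*\cD_Y .
\]
Theorem \ref{main D} gives $C$ an exhaustive filtration, which is bounded below since $X$ is now quasi-compact. The complex $\gr C$ is the Koszul complex computing $\gr\cM\otimes^L_{\gr\cD_X}\cO_X[\eta]$. So each of its cohomology sheaves $\cG$ is a graded $\cO_X[\eta]$-module, locally of finite presentation and supported on $W$.

Each $H^i(X,\cG_j)$ is finite over $A$, by Kiehl's theorem \cite{Kie67}. Let $\cG'$ be the coherent sheaf on $X\times\mathbb P^{m-1}$ attached to $\cG$. Relative GAGA and Serre vanishing (see \cite{Con06}) give, for $j\gg0$,
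\[
H^i(X,\cG_j)=H^0\bigl(Y\times\mathbb P^{m-1},(R^i(f\times1)_*\cG')(j)\bigr).
\]
The higher direct image is coherent, by Kiehl's theorem again. Hence $H^i(X,\cG)$ is a finite $A[\eta]$-module with the stated support, and its formation commutes with restriction to affinoid subdomains of $Y$. The same then holds for $H^i(X,\gr C)$.

The graded module of $H^i(X,C)$ is a subquotient of $H^i(X,\gr C)$. So $H^i(X,C)$ is finitely generated over $\cD_Y(Y)$, with the stated characteristic variety. Its compatibility with restriction follows from that of $R\Gamma(X,\gr C)$, as the filtration is exhaustive and bounded below.
\end{proof}

\subsection{Holonomicity}
It remains to bound the dimension of $f_\pi(W)$.

\begin{proof}[Proof of Corollary \ref{main push}]
Say that a one-form on a reduced rigid space \emph{vanishes} if it is zero on the smooth locus. By generic smoothness, a form vanishes if its pullback along a proper surjection does.

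Conversely, suppose that $\omega$ vanishes on $Z$, and let $V\to Z$ be any map from a reduced space. Take a resolution $Z'\to Z$ (\cite{Tem12}). The pullback of $\omega$ to $Z'$ is zero, hence so is its pullback to $(V\times_ZZ')_{\mathrm{red}}$. This space is proper and surjective over $V$, so the pullback of $\omega$ to $V$ vanishes.

The Liouville form $\lambda_X$ vanishes on the conic Lagrangian $\Lambda$, and $f_d^*\lambda_X=f_\pi^*\lambda_Y$. So $\lambda_Y$ vanishes on $f_\pi(W)$. This subset is therefore isotropic, and has dimension at most $m$. We conclude by Lemma \ref{coherence}.
\end{proof}

\begin{thebibliography}{Mal96}
\bibitem[Bjo93]{Bjo93} J.-E. Bj\"ork, \emph{Analytic $\cD$-modules and applications}, Kluwer, 1993.
\bibitem[Con06]{Con06} B. Conrad, \emph{Relative ampleness in rigid geometry}, Ann. Inst. Fourier 56 (2006), 1049--1126.
\bibitem[Fri67]{Fri67} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. 4 (1967), 118--138.
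\bibitem[Gab81]{Gab81} O. Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981), 445--468.
\bibitem[Kas76]{Kas76} M. Kashiwara, \emph{B-functions and holonomic systems}, Invent. Math. 38 (1976), 33--53.
\bibitem[KK81]{KK81} M. Kashiwara and T. Kawai, \emph{On holonomic systems of microdifferential equations III: systems with regular singularities}, Publ. RIMS 17 (1981), 813--979.
\bibitem[KV14]{KV14} M. Kashiwara and K. Vilonen, \emph{Microdifferential systems and the codimension-three conjecture}, Ann. of Math. 180 (2014), 573--620.
\bibitem[Ked11]{Ked11} K. S. Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: excellent schemes}, J. Amer. Math. Soc. 24 (2011), 183--229.
\bibitem[Kie67]{Kie67} R. Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967), 191--214.
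\bibitem[Lev75]{Lev75} A. H. M. Levelt, \emph{Jordan decomposition for a class of singular differential operators}, Ark. Mat. 13 (1975), 1--27.
\bibitem[Mal81]{Mal81} B. Malgrange, \emph{R\'eduction d'un syst\`eme microdiff\'erentiel aux points g\'en\'eriques I}, Compositio Math. 44 (1981), 133--143.
\bibitem[Mal94]{Mal94} B. Malgrange, \emph{Filtration des modules holonomes}, in Analyse alg\'ebrique des perturbations singuli\`eres II, Travaux en Cours 48, Hermann, 1994, 35--41.
\bibitem[Mal96]{Mal96} B. Malgrange, \emph{Connexions m\'eromorphes II: le r\'eseau canonique}, Invent. Math. 124 (1996), 367--387.
\bibitem[Mat80]{Mat80} H. Matsumura, \emph{Commutative algebra}, second edition, Benjamin/Cummings, 1980.
\bibitem[MN91]{MN91} Z. Mebkhout and L. Narv\'aez-Macarro, \emph{La th\'eorie du polyn\^ome de Bernstein--Sato pour les alg\`ebres de Tate et de Dwork--Monsky--Washnitzer}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991), 227--256.
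\bibitem[Sch85]{Sch85} P. Schapira, \emph{Microdifferential systems in the complex domain}, Springer, 1985.
\bibitem[Tem12]{Tem12} M. Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012), 2207--2254.
\bibitem[Wie26]{Wie26} F. Wiersig, \emph{A fully faithful $p$-adic Riemann--Hilbert functor for filtered coherent $\cD$-modules}, arXiv:2609.24123.
\end{thebibliography}
\end{document}
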